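\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand\norm[1]{\left\|#1\right\|}
\newcommand\inn[1]{\left\langle #1\right\rangle}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The optimal growth gap]{The optimal growth gap\\ for discrete subgroups of $p$-adic $\SL_3$}
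\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lattice in $\SL_3(\Q_p)$ has growth exponent $2$, and property $(T)$ forces every other discrete subgroup to have exponent at most $3/2$. We show that the supremum of the exponents of non-lattices tends to $5/4$ as $p\to\infty$. The upper bound holds on every $\widetilde A_2$ building of order $q$: on a quotient with infinite volume and bounded stabilizers, the Hecke operator has norm $O(q^{5/4}\log^4q)$. This estimate fails for general unitary representations, and we derive it from incidence geometry in the links. The matching examples are Zariski dense free groups, built from large sets of pairwise opposite flags. The method also shows that small sets in any finite quotient have average degree $O(q)$, as they do in Ramanujan complexes.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Optimal growth exponents}\label{sec:examples}

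In a simple group with property $(T)$, a discrete subgroup of infinite covolume grows more slowly than a lattice, by a definite amount. This paper is concerned with the true size of that gap. We determine it for $\SL_3(\Q_p)$, up to an error which tends to zero with $p$. The answer lies strictly between the two values suggested by representation theory, namely the property $(T)$ bound and the tempered bound. The general results concern groups acting on buildings, but we begin with their concrete consequences.

Let $F$ be a non-archimedean local field with residue field $\F_q$ and uniformizer $\varpi$, normalized by $|\varpi|=q^{-1}$. For $g\in G=\SL_3(F)$, let $\norm g$ be the largest absolute value of an entry.

\begin{Def}\label{def:delta}
The \emph{growth exponent} of a discrete subgroup $\Gamma\subset G$ is
$$\delta(\Gamma)=\limsup_{T\to\infty}\frac{\log\#\{\gamma\in\Gamma:\ \|\gamma\|\,\|\gamma^{-1}\|\le T\}}{\log T}.$$
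We write $\delta_{\max}(F)$ for the supremum of $\delta(\Gamma)$ over all discrete subgroups which are not lattices.
\end{Def}

Lattices have $\delta=2$, and property $(T)$ gives $\delta_{\max}(F)\le3/2$. If $L^2(\Gamma\backslash G)$ is tempered, the matrix coefficient bound of \cite{CHH} gives $\delta(\Gamma)\le1$. The corollaries below are proved in \S\ref{sec:proofs}.

\subsection{The fields $\Q_p$}

\begin{Cor}\label{ex:1}
There is an absolute constant $C$ such that every non-archimedean local field $F$ of characteristic zero satisfies
\begin{equation}\label{eq:main}
\delta_{\max}(F)\le\frac54+\frac{4\log\log q+C}{\log q}.
\end{equation}
For every $\eta>0$ and every sufficiently large prime $p$, the group $\SL_3(\Q_p)$ has a Zariski dense discrete free subgroup with $\delta>5/4-\eta$. Consequently
$$\lim_{p\to\infty}\delta_{\max}(\Q_p)=\frac54 .$$
\end{Cor}

We make three comments on earlier work.
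\begin{enumerate}
\item The growth gap was found by Corlette \cite{Co} for the Kazhdan groups of real rank one, and extended to real groups of higher rank by Leuzinger \cite{Le} and Quint \cite{Qu}. Their bounds use only that $L^2(\Gamma\backslash G)$ has no invariant vector. Combined with the decay estimates of \cite{CMS,Oh}, this argument gives $3/2$ for $\SL_3(F)$. It can give no more, since the representation $L^2(F^3)$ attains those estimates.
\item Fr\k{a}czyk and Oh \cite{FO} showed that Zariski dense subgroups of $\SO(n,2)$ nearly attain the property $(T)$ bound. They asked whether the bound can be improved for Zariski dense subgroups of other groups of higher rank, such as $\SL_n(\R)$. Corollary \ref{ex:1} answers the $p$-adic form of this question for $\SL_3$ and large $p$, with the asymptotically optimal constant. It assumes neither Zariski density nor finite generation. We know of no earlier improvement on $3/2$ over a $p$-adic field.
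\item Our result is asymptotic in $q$. We do not compute $\delta_{\max}(\Q_p)$ for an individual $p$, and we make no claim about real groups.
\end{enumerate}

\subsection{Residue fields of square order}

\begin{Cor}\label{ex:2}
If $q$ is a square, every cocompact lattice of $\SL_3(F)$ contains a finitely generated Zariski dense free subgroup with $\delta=5/4$.
\end{Cor}

\subsection{Non-tempered subgroups}
A finitely generated subgroup of $G$ is \emph{Borel Anosov} if both ratios of consecutive singular values of its elements grow exponentially in the word length. Kim, Minsky and Oh \cite{KMO} conjectured that Borel Anosov subgroups of real groups of higher rank are tempered, and Lutsko, Weich and Wolf \cite{LWW} proved this outside type $A_2$. In type $A_2$ the non-archimedean analogue is false.

\begin{Cor}\label{ex:3}
If $q\ge4$, every cocompact lattice of $G=\SL_3(F)$ contains a Zariski dense Borel Anosov subgroup $\Gamma$ for which $L^2(\Gamma\backslash G)$ is not tempered.
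\end{Cor}

\subsection{Small sets in finite quotients}

\begin{Cor}\label{ex:4}
There is an absolute constant $C$ with the following property. Let $Y$ be a finite quotient of an $\widetilde A_2$ building of order $q\ge3$ by a free type-preserving action. If a set $S$ contains at most a proportion $q^{-C\log\log q}$ of the vertices of $Y$, then $S$ spans at most $Cq\,\#S$ edges.
\end{Cor}

The link of a vertex shows that the order of magnitude $q$ is optimal. For Ramanujan complexes \cite{LSV} the bound follows from their spectrum. For general quotients the local spectral method \cite{Ga,Op} gives $q^{3/2}$ in place of $q$.

\subsection{Organisation of the paper}
Section \ref{sec:set} describes the setting of groups acting on buildings. In Section \ref{sec:gen} we bound the growth exponent from below by a construction, and from above by the norm of a Hecke operator. That norm is estimated in Section \ref{sec:spec}, which is the main part of the paper. Section \ref{sec:proofs} deduces the corollaries.

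\section{Notation and general set-up}\label{sec:set}

\subsection{Outline}
Both bounds turn on the size $q^{3/2}$. In a projective plane of order $q$, a set of points and a set of lines which are much larger than this have roughly the expected number of incidences. Up to this size they may have very few, and we use such configurations to embed trees of large valence in the building.

Conversely, suppose that the Hecke operator on an infinite quotient has norm well above $q^{5/4}$. We find a level set of an approximate eigenfunction whose relevant neighbours are too numerous to avoid incidences. This produces many triangles. Joining points and intersecting lines then turns the triangles into a bipartite graph which is denser than the norm allows.

\subsection{The building}
Let $X$ be an $\widetilde A_2$ building of finite order $q\ge2$, possibly exotic. We also write $X$ for its vertex set, and $\dist$ for the graph distance. With equilateral chambers $X$ is a CAT(0) space \cite[II.10A]{BrH}. Vertices have types in $\Z/3\Z$, and we write $x\to y$ if $x,y$ are adjacent and the type of $y$ exceeds that of $x$ by one.

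The vertices $y$ with $x\to y$ are the \emph{points at $x$}, and those with $y\to x$ are the \emph{lines at $x$}. With adjacency as incidence, they form a projective plane with $N=q^2+q+1$ points. In particular:
\begin{equation}\label{eq:axiom}
\begin{gathered}
\text{two distinct neighbours of $x$ of the same type have}\\
\text{exactly one common neighbour in the link of $x$.}
\end{gathered}
\end{equation}
Reversing all arrows exchanges points and lines, and we refer to this symmetry as duality.

Let $\Gamma$ be a group acting on $X$ by type-preserving automorphisms. We consider two conditions. The first is in force throughout.

\smallskip
\noindent{\bf Assumption 1:} {\it bounded stabilizers.} We have $\sup_{x\in X}\#\Gamma_x<\infty$.

\smallskip
\noindent{\bf Assumption 2:} {\it infinite covolume.} We have $\sum_{x\in\Gamma\backslash X}1/\#\Gamma_x=\infty$.
\smallskip

For any vertex $o$ put
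$$\delta(\Gamma)=\limsup_{n\to\infty}\frac1n\log_q\#\{\gamma\in\Gamma:\ \dist(o,\gamma o)\le n\}.$$
This does not depend on $o$. It agrees with Definition \ref{def:delta}, because $q^{\dist(o,go)}=\|g\|\,\|g^{-1}\|$ at the standard vertex of the building of $\SL_3(F)$.

\subsection{Weights and the Hecke operator}
Let $S$ be a $\Gamma$-invariant set of tuples of vertices. A \emph{weight} on $S$ is a $\Gamma$-invariant function $\omega\ge0$, and its \emph{mass} is
$$\norm\omega_1=\sum_{s\in\Gamma\backslash S}\frac{\omega(s)}{\#\Gamma_s}.$$
We put $|S|=\norm{1_S}_1$, and keep $\#$ for ordinary cardinality. If $\pi:S\to S'$ is equivariant, then $\pi_*\omega(s')=\sum_{\pi(s)=s'}\omega(s)$ is a weight of the same mass as $\omega$. Double counting is therefore valid. An invariant set is \emph{cofinite} if it consists of finitely many orbits, and a weight is cofinite if its support is.

The same measure on $\Gamma\backslash X$ defines spaces $\ell^s$ of invariant functions on $X$. By Assumption 1 every function in $\ell^2$ is bounded, so $\ell^2\subset\ell^s$ for $s\ge2$. The operators
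$$Af(x)=\sum_{x\to y}f(y),\qquad A^*f(x)=\sum_{y\to x}f(y)$$
are adjoint on $\ell^2$. They commute, because \eqref{eq:axiom} matches the common points at two distinct vertices bijectively with their common lines. We set
$$\lambda=\norm A_{\ell^2\to\ell^2}\in[1,N].$$

\begin{Def}
For $a,b>0$, an \emph{$(a,b)$-pair} consists of non-empty cofinite sets $U,V\subset X$ such that $V$ contains at least $a$ points at each $u\in U$, and $U$ contains at least $b$ lines at each $v\in V$.
\end{Def}

For such a pair $\inn{A1_V,1_U}\ge\max(a|U|,b|V|)$, and hence
\begin{equation}\label{eq:pair}
ab\le\lambda^2.
\end{equation}
Constants implied by $\ll$, $\gg$ and $O(\cdot)$ are absolute unless a subscript indicates otherwise.

\section{Bounding the growth exponent}\label{sec:gen}

\subsection{A lower bound}
Flags $(x_i,\ell_i)$ of a projective plane are \emph{pairwise opposite} if $x_i\in\ell_j$ holds exactly when $i=j$.

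\begin{Theorem}\label{thm:lower}
Suppose that $\PP^2(\F_q)$ has $r\ge q+2$ pairwise opposite flags. Then every cocompact lattice $\Lambda\subset\SL_3(F)$ contains a finitely generated free subgroup $\Gamma$ which is Zariski dense and Borel Anosov, with
$$\delta(\Gamma)=\tfrac12\log_q\big(q(r-1)\big).$$
\end{Theorem}

\begin{proof}
The lattice is residually finite and has finitely many conjugacy classes of torsion elements, so we may assume it is torsion-free. Let $X$ be the building of $\SL_3(F)$ and $Y=\Lambda\backslash X$. We construct a finite bipartite graph by a matching argument of the kind familiar from Leighton's theorem \cite{Lei}.

Let $\mathcal F$ be the given set of flags. Identify the chambers at each type $0$ vertex $y$ of $Y$ with the flags of $\PP^2(\F_q)$. For each such $y$ and each $g\in\PGL_3(\F_q)$ take a black vertex, with $r$ half-edges labelled by the chambers in $g\mathcal F$. Since $\PGL_3(\F_q)$ is transitive on flags, all chambers of $Y$ occur as labels the same number $h$ of times. For each edge of $Y$ joining types $1$ and $2$ take $h$ white vertices, each with $q+1$ half-edges labelled by the chambers on that edge. Every chamber now labels $h$ black and $h$ white half-edges, and we join these in pairs.

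Map the resulting graph to $Y$ by sending each edge to the altitude of its chamber, from the type $0$ vertex to the midpoint of the opposite side. At a black vertex two distinct altitudes make angle $\pi$, because their chambers are opposite. At a white vertex they also make angle $\pi$, because they are perpendicular to a common side and lie in different chambers.

Let $\mathcal T$ be the universal cover of a component of the graph. The lifted map $\mathcal T\to X$ takes geodesics to local geodesics, and these are geodesics since $X$ is CAT(0). Thus $\mathcal T$ embeds isometrically in $X$. The fundamental group of the component therefore embeds in $\Lambda$, as a free group $\Gamma$ acting freely and cocompactly on $\mathcal T$.

Fix a black vertex $o\in\mathcal T$. There are $rq\,(q(r-1))^{n-1}$ vertices of $\mathcal T$ at $2n$ edges from $o$. The segment from $o$ to any of them bisects a Weyl chamber, so that vertex is in relative position $\operatorname{diag}(\varpi^{-n},1,\varpi^n)$ and at graph distance $2n$. This gives the value of $\delta(\Gamma)$ and the Anosov property.

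It remains to prove Zariski density. Each end of $\mathcal T$ is a regular point at infinity, and so defines a flag of $\PP^2(F)$. Distinct ends define opposite flags. Let $(x_i,\ell_i)$ be the $r$ flags of $\PP^2(\F_q)$ used at $o$. The flag of an end in the $i$-th branch at $o$ reduces modulo $\varpi$ to $(x_i,\ell_i)$. A non-trivial element of $\Gamma$ has three eigenvalues of distinct absolute values, and its attracting and repelling flags are given by the ends of its axis. For any subgroup of finite index, these pairs of ends are dense in $\partial\mathcal T\times\partial\mathcal T$.

Suppose that $\Gamma$ is not Zariski dense. Over an algebraic closure, a proper connected subgroup of $\SL_3$ preserves a line, a point or a smooth conic. So a subgroup of finite index in $\Gamma$ does the same.

An invariant line contains the attracting point of an element unless it is the repelling line, and it is the line of at most one end. Its reduction therefore contains every $x_i$, and $r\le q+1$. The case of an invariant point is dual.

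An invariant conic contains all attracting points, so it is defined over $F$, and the attracting lines are its tangents. Reduce a primitive equation modulo $\varpi$. We obtain a conic through all the $x_i$, with tangent $\ell_i$ whenever $x_i$ is a smooth point. If it is smooth or a double line, then $r\le q+1$. If it is a pair of distinct lines, each line contains at most one smooth point $x_i$, and $r\le3$. Every case contradicts $r\ge q+2$.
\end{proof}

\subsection{An upper bound}

\begin{Theorem}\label{thm:upper}
There is an absolute constant $C$ such that every group acting on an $\widetilde A_2$ building of order $q$ and satisfying Assumptions 1 and 2 has
$$\delta(\Gamma)\le\frac54+\frac{4\log\log q+C}{\log q}.$$
\end{Theorem}

\begin{proof}
The number of paths of length $j$ from $o$ to $\Gamma o$ is
$$\big((A+A^*)^j1_{\Gamma o}\big)(o)=\frac{\inn{(A+A^*)^j1_{\Gamma o},1_{\Gamma o}}}{\norm{1_{\Gamma o}}_2^2}\le(2\lambda)^j.$$
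Hence $q^{\delta(\Gamma)}\le2\lambda$, and the result follows from Theorem \ref{thm:spec} below.
\end{proof}

\subsection{Optimality}
The two bounds agree asymptotically whenever $\PP^2(\F_q)$ has $q^{3/2-o(1)}$ pairwise opposite flags. We verify this in \S\ref{sec:proofs} when $q$ is a prime or a square.

\begin{remark}
Assumption 1 cannot be weakened to finiteness of the stabilizers. Consider the discrete subgroup $\SL_2(\F_q[t])\ltimes\F_q[t]^2$ of $\SL_3(\F_q((t^{-1})))$, which is not a lattice. There are $\gg_qT^2$ matrices $g\in\SL_2(\F_q[t])$ with $\norm g\le T$. For each of them, the conditions $\norm v\le T$ and $\|g^{-1}v\|\le T$ define a box containing $\gg_qT$ vectors $v\in\F_q[t]^2$. This group therefore has $\delta\ge3/2$.
\end{remark}

\section{Spectral estimates}\label{sec:spec}

The aim of this section is the following estimate.

\begin{Theorem}\label{thm:spec}
Under Assumptions 1 and 2 we have $\lambda\ll q^{5/4}\log^4q$.
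\end{Theorem}

Assumption 2 is not used in \S\S\ref{sec:exchange}--\ref{sec:level}.

\subsection{Three standard tools}
The first is the property $(T)$ bound, in the form given by Garland's method \cite{Ga,Op}. Put $M=(A+A^*)/2N$.

\begin{Lemma}\label{lem:garland}
If $|X|=\infty$, then $\lambda\ll q^{3/2}$. If $|X|<\infty$, then every invariant set $S\subset X$ satisfies
$$\inn{M1_S,1_S}\le|S|^2/|X|+2q^{-1/2}|S|.$$
\end{Lemma}

\begin{proof}
The normalized adjacency operator of a link has eigenvalues $\pm1$ and $\pm\theta$, where $\theta=\sqrt q/(q+1)<1/2$. For real $f\in\ell^2$, the average of $f(y)f(z)$ over the edges $yz$ of the link of $x$ is therefore at most
$$(Mf)(x)^2+\theta\big(M(f^2)(x)-(Mf)(x)^2\big).$$
Summing over $x$ gives the operator inequality $M\le M^2+\theta(1-M^2)$. So the spectrum of $M$ lies in $[-1,\theta/(1-\theta)]\cup\{1\}$. If $1$ belongs to the spectrum, it is isolated and hence an eigenvalue, and its eigenfunctions are constant. Both claims follow, since $\theta/(1-\theta)\le2q^{-1/2}$ and, by positivity, $\lambda\le2N\sup_{\norm f_2=1}\inn{Mf,f}$.
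\end{proof}

The second is the mixing lemma for projective planes (see \cite{Ha}). Given a non-empty set $P$ of points, call a line $\ell$ \emph{balanced} if
$$\#P/4q\le\#(P\cap\ell)\le2\,\#P/q.$$

\begin{Lemma}\label{lem:mixing}
At most $9q^3/\#P$ lines are unbalanced, and they have at most $5q^2$ incidences with $P$.
\end{Lemma}

\begin{proof}
Put $n=\#P$ and $n_\ell=\#(P\cap\ell)$. The mean $\bar n=(q+1)n/N$ of $n_\ell$ lies in $[2n/3q,n/q]$. Since $\sum n_\ell^2=n^2+qn$, we have $\sum(n_\ell-\bar n)^2\le qn$. An unbalanced line has $|n_\ell-\bar n|\ge n/3q$, which gives the first claim. The lines with $n_\ell<n/4q$ thus have at most $9q^2/4$ incidences. A line with $n_\ell>2n/q$ satisfies $n_\ell\le2q(n_\ell-\bar n)^2/n$, so these lines have at most $2q^2$ incidences.
\end{proof}

The third is a weighted form of the usual passage from average degree to minimum degree. We refer to it as \emph{pruning against} the weights $\nu_i$.

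\begin{Lemma}\label{lem:prune}
Let $\omega$ be a cofinite weight on $S$ of mass at least $Z/2>0$. Let $\pi_i:S\to S_i$ be at most four equivariant maps, and let $\nu_i$ be weights on $S_i$ of mass at most $Z$. Then $\omega$ has a non-zero restriction $\omega'$ to an invariant subset such that $(\pi_i)_*\omega'\ge\nu_i/10$ on the support of $(\pi_i)_*\omega'$, for every $i$.
\end{Lemma}

\begin{proof}
Whenever the current weight satisfies $0<(\pi_i)_*\omega(s)<\nu_i(s)/10$, replace it by zero on $\pi_i^{-1}(\Gamma s)$. The process terminates, and each pair $(i,\Gamma s)$ is used at most once. The total loss of mass is at most $4Z/10<Z/2$.
\end{proof}

\subsection{From triangles to dense pairs}\label{sec:exchange}
By a \emph{triangle} we mean a triple $(u,x,v)$ with $x\to u\to v\to x$. For a weight $t$ on triangles, we write $t(u)$, $t(x)$, $t(v)$, $t(u,x)$ and $t(x,v)$ for its push-forwards to the indicated coordinates. The next proposition is the geometric core of the argument.

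\begin{Prop}\label{prop:exchange}
Let $a_1,a_2>0$ and $200\le k_1,k_2\le q$. Let $t$ be a non-zero cofinite weight on triangles which satisfies, on its support,
$$t(u,x)\le\min\Big\{\frac{t(u)}{a_1},\frac{t(x)}{k_1}\Big\},\qquad
t(x,v)\le\min\Big\{\frac{t(v)}{a_2},\frac{t(x)}{k_2}\Big\}.$$
Then there is an $\big(\frac{a_2k_1}{3000q},\frac{a_1k_2}{3000q}\big)$-pair, each of whose vertices is adjacent to a vertex $u$ or $v$ of a triangle in the support. In particular,
\begin{equation}\label{eq:exchange}
\lambda^2\gg(a_1k_1)(a_2k_2)/q^2.
\end{equation}
\end{Prop}

\begin{proof}
Fix $x$ with $t(x)>0$, and work in the plane at $x$. Choose a point $u$ and a line $v$ independently, with laws
$$\alpha(u)=t(u,x)/t(x)\le1/k_1,\qquad\beta(v)=t(x,v)/t(x)\le1/k_2.$$
For a line $y$ let $\alpha[y]$ be the $\alpha$-measure of the points on it. For a point $z$ let $\beta[z]$ be the $\beta$-measure of the lines through it. Two distinct points lie on only one line, so
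$$\Pr(u\in v)^2\le\sum_v\beta(v)\alpha[v]^2\le\frac1{k_1}+\frac1{k_2}\sum_{u\ne u'}\alpha(u)\alpha(u')\le\frac1{100}.$$

If $u\notin v$, choose a line $y$ through $u$ uniformly, and let $z=y\cap v$. Then $z$ is uniform on $v$, and $z\ne u$, $y\ne v$. Given $u$ and $v$, the mean of $\alpha[y]$ is at most $1/k_1+1/(q+1)\le2/k_1$. Dually, the mean of $\beta[z]$ is at most $2/k_2$. By Markov's inequality, with probability at least $7/10$ we have
\begin{equation}\label{eq:good}
u\notin v,\qquad\alpha[y]\le20/k_1,\qquad\beta[z]\le20/k_2.
\end{equation}

Now let $x$ vary. Give each configuration $(x,u,v,y,z)$ satisfying \eqref{eq:good} the weight
$$\frac{t(x)\alpha(u)\beta(v)}{q+1}=\frac{t(u,x)\beta(v)}{q+1}.$$
The total mass is at least $\norm t_1/2$. Note that $u\to y$, $z\to v$ and $z\to y$. Prune against the four weights
$$\frac{t(u)}N\ \text{on }(u,y),\qquad\frac{t(u,x)}{q+1}\ \text{on }(x,u,y),$$
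$$\frac{t(v)}N\ \text{on }(v,z),\qquad\frac{t(x,v)}{q+1}\ \text{on }(x,v,z),$$
each of which has mass $\norm t_1$.

Consider a surviving edge $(u,y)$. It carries weight at least $t(u)/10N$, while a single $x$ contributes at most $t(u,x)/(q+1)\le t(u)/(a_1(q+1))$. So it survives with at least $a_1/(10(q+1))$ vertices $x$.

Each of the resulting triples $(x,u,y)$ carries weight at least $t(u,x)/(10(q+1))$. By \eqref{eq:good}, a single $z$ contributes at most $20\,t(u,x)/(k_2(q+1))$. So the triple survives with at least $k_2/200$ vertices $z$.

Different choices of $x$ give different vertices $z$. Indeed, $u$ and $z$ are distinct neighbours of $y$ of the same type, so by \eqref{eq:axiom} they determine their common neighbour $x$ in the link of $y$. Hence every surviving $y$ occurs with at least $a_1k_2/3000q$ vertices $z$. Dually, every surviving $z$ occurs with at least $a_2k_1/3000q$ vertices $y$. The surviving vertices $z$ and $y$ form the required pair, and \eqref{eq:exchange} follows from \eqref{eq:pair}.
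\end{proof}

\subsection{Amplification of dense pairs}
Once both degrees of a pair exceed a large multiple of $q$, a denser pair lies next to it.

\begin{Prop}\label{prop:square}
There is an absolute constant $c_0>0$ with the following property. If $q\ge200$ and $(U,V)$ is an $(a,b)$-pair with $a,b\ge1000q$, then there is an $(a',a')$-pair within distance $1$ of $U\cup V$, where
$$a'=c_0\min\{ab/q,\ q^2\}.$$
\end{Prop}

\begin{proof}
Let $t_0$ be the indicator of the triangles $(u,x,v)$ with $u\in U$ and $v\in V$. Let $P_u$ be the set of points at $u$ which belong to $V$. Then $x$ is a line at $u$, and
$$t_0(u)=(q+1)\#P_u,\qquad t_0(u,x)=\#(P_u\cap x).$$
Discard the triangles for which $x$ is unbalanced for $P_u$, and those for which the dual condition holds at $v$. By Lemma \ref{lem:mixing} this removes at most $1/100$ of the mass. Prune the rest against $t_0(u)$, $t_0(v)$, $t_0(u,x)$ and $t_0(x,v)$. On its support, the resulting indicator $t$ satisfies
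$$t(u)\ge\frac{(q+1)\#P_u}{10},\qquad\frac a{40q}\le t(u,x)\le\frac{2\,\#P_u}q,$$
and the dual inequalities. In particular $t(u,x)\le20\,t(u)/q^2$ and $t(x,v)\le20\,t(v)/q^2$.

The surviving triangles through $x$ form a bipartite graph in its link, with $t(x)$ edges and no $4$-cycle. The degrees on the two sides are at least $a_0=a/40q\ge25$ and $b_0=b/40q\ge25$. There are thus at least $t(u,x)(b_0-1)$ vertices at distance two from $u$, and each has degree at least $a_0$. Hence $t(x)\ge\frac12a_0b_0\,t(u,x)$, and dually $t(x)\ge\frac12a_0b_0\,t(x,v)$. Apply Proposition \ref{prop:exchange} with $a_1=a_2=q^2/20$ and $k_1=k_2=\min\{a_0b_0/2,q\}$.
\end{proof}

\subsection{A level set with two dense sides}\label{sec:level}
We need a set of vertices which nearly realizes the norm of $A$ and that of $A^*$, and has large degree in both directions. An approximate eigenfunction in $\ell^2$ need not provide one. We use $\ell^s$ with $s$ slightly larger than $2$, which favours the large values of the function. This is where the bound on the stabilizers enters.

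\begin{Prop}\label{prop:level}
Suppose that $q$ is sufficiently large and $\lambda\ge q^{5/4}$. Then there are non-empty cofinite sets $W,V,V'\subset X$, numbers $d,d'\ge q^{10/9}$, and a number $1\le L\ll\log^4q$, such that:
\begin{enumerate}
\item at each $w\in W$, at least $d$ points belong to $V$ and at least $d'$ lines belong to $V'$;
\item $|V|\le L(d/\lambda)^2|W|$ and $|V'|\le L(d'/\lambda)^2|W|$.
\end{enumerate}
\end{Prop}

\begin{proof}
Put $\kappa=64/\log_2q$ and $s=2+\kappa$. Choose $\lambda_0<\lambda<\lambda_1$ with $(\lambda_0/\lambda_1)^{2s}>9/10$. The functions $1_{\Gamma o}$ span a dense subspace of $\ell^2$. So for some $o$, the spectral measure of $1_{\Gamma o}$ for $AA^*$ charges $(\lambda_0^2,\infty)$. Define
$$g_n=\sum_{i,j\ge n}\lambda_1^{-i-j}A^i(A^*)^j1_{\Gamma o}\ \in\ \ell^2\subset\ell^s.$$
The term $i=j=n$ shows that $g_n(o)\ge c\,(\lambda_0/\lambda_1)^{2n}$ with $c>0$ independent of $n$. Hence $\norm{g_{n+1}}_s^s\ge\frac9{10}\norm{g_n}_s^s$ for some $n$. Put $f=g_n$ and $h=g_{n+1}$. Since $A$ and $A^*$ commute,
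\begin{equation}\label{eq:super}
\lambda_1h\le Af\le\lambda_1f,\qquad\lambda_1h\le A^*f\le\lambda_1f.
\end{equation}

Choose $w\in\Gamma\backslash X$ at random, with probability proportional to $f(w)^s/\#\Gamma_w$. The ratio $h/f$ lies in $[0,1]$, and its mean is at least $\norm h_s^s/\norm f_s^s\ge9/10$. So with probability at least $4/5$, both $Af(w)$ and $A^*f(w)$ are at least $\lambda_1f(w)/2$.

Let $\varphi(w)$ be the contribution to $Af(w)$ of the points $v$ with $f(v)>q^{1/8}f(w)$. For these points $f(w)^\kappa\le2^{-8}f(v)^\kappa$. By double counting and \eqref{eq:super},
$$\norm{f^{s-1}\varphi}_1\le2^{-8}\norm{f^{s-1}A^*f}_1\le2^{-8}\lambda_1\norm f_s^s.$$
Thus $\varphi(w)\le\lambda_1f(w)/8$ outside an event of probability at most $1/32$. The points with $f(v)<f(w)/q$ contribute at most $Nf(w)/q\le\lambda_1f(w)/8$. The dual statements hold for $A^*$. Therefore, with probability at least $1/2$, the neighbours $v$ satisfying
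$$q^{-1}\le f(v)/f(w)\le q^{1/8}$$
contribute at least $\lambda f(w)/4$ to each of $Af(w)$ and $A^*f(w)$.

The sets $X_i=\{2^i\le f<2^{i+1}\}$ are cofinite by Assumption 1. If $w\in X_i$, the neighbours above lie in sets $X_{i-j}$ with $\frac12q^{-1/8}\le2^j\le2q$. Let $J\ll\log q$ be the number of such integers $j$. By the pigeonhole principle there are fixed $j,j'$ in this range such that, with probability at least $1/(2J^2)$, the vertex $w\in X_i$ has at least
$$d=\frac{2^j\lambda}{8J}\ \text{ points in }X_{i-j}\qquad\text{and}\qquad d'=\frac{2^{j'}\lambda}{8J}\ \text{ lines in }X_{i-j'}.$$
Let $W_i\subset X_i$ be the set of these vertices. Then
$$\sum_i\big(2^{s(i-j)}|X_{i-j}|+2^{s(i-j')}|X_{i-j'}|\big)\ll J^2\sum_i2^{si}|W_i|.$$
Both sums are finite, so the same inequality holds for a single index $i$ with $W_i\ne\emptyset$. Take $W=W_i$, $V=X_{i-j}$ and $V'=X_{i-j'}$. Since $2^{\kappa j}\le(2q)^\kappa\ll1$, we get
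$$|V|\ll J^24^j|W|\ll J^4(d/\lambda)^2|W|,$$
and likewise for $V'$. Finally $d,d'\gg q^{9/8}/\log q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spec}}
Since $\lambda\le N$, we may assume that $q$ is large. We may also assume that $\lambda\ge q^{5/4}$. Take the data of Proposition \ref{prop:level}, with $d\le d'$ by duality, and define $k,k'$ by
\begin{equation}\label{eq:k}
dk=d'k'=\lambda^2/L.
\end{equation}
Then $k|V|\le d|W|$ and $k'|V'|\le d'|W|$. We shall prove that
\begin{equation}\label{eq:goal}
k,k'\ll q\qquad\text{and}\qquad dd'\ll L^2q^3.
\end{equation}
This gives $\lambda^4=L^2\,dd'\,kk'\ll L^4q^5$, which is the theorem.

\smallskip
\noindent\emph{Step 1: the bound on $k$ and $k'$.}
The edges $w\to v$ from $W$ to $V$ have mass at least $d|W|$. Pruning against the constant weights $d$ on $W$ and $k$ on $V$ gives a $(d/10,k/10)$-pair. If $k\ge10^4q$, then Proposition \ref{prop:square} and \eqref{eq:pair} yield
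$$\lambda\gg\min\{\lambda^2/(Lq),\ q^2\}.$$
This is impossible for large $q$, since $q^{5/4}\le\lambda\ll q^{3/2}$ by Lemma \ref{lem:garland}. Hence $k<10^4q$, and dually $k'<10^4q$.

\smallskip
\noindent\emph{Step 2: many triangles.}
We may assume that $dd'\ge18q^3$. Suppose that at $w\in W$ there are $d_w\ge d$ points in $V$ and $d'_w\ge d'$ lines in $V'$. By Lemma \ref{lem:mixing}, at least half of these lines are balanced for this set of points. Give the weight $dd'/(d_wd'_w)\le1$ to each triangle $(w,v',v)\in W\times V'\times V$ in which $v'$ is balanced. The total mass is at least
$$Z=dd'|W|/8q,$$
and each edge $(w,v')$ carries weight at most $2d/q$.

For an edge $v\to v'$, let $n(v,v')$ be the number of vertices of $W$ adjacent to both ends. By \eqref{eq:axiom}, two distinct such vertices determine $v'$ once $v$ is given. Hence
$$\norm{n(n-1)}_1\le\norm{A^*1_W}_2^2\le\lambda^2|W|.$$
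Discard the triangles with $n(v,v')>\mu$, where
$$\mu=1+\frac{16q\lambda^2}{dd'}.$$
Their mass is at most $\lambda^2|W|/(\mu-1)=Z/2$. Prune the rest against the constant weights of mass $Z$ on $W$, $V'$ and $V$. On its support, the resulting weight $t$ satisfies
\begin{gather*}
t(w)\ge\frac{dd'}{80q},\qquad t(v')\ge\frac{dk'}{80q},\qquad t(v)\ge\frac{d'k}{80q},\\
t(w,v')\le\frac{2d}q,\qquad t(v',v)\le\mu.
\end{gather*}

\smallskip
\noindent\emph{Step 3: the bound on $dd'$.}
Put $R=\lambda^2/(80Lq^2\mu)$. By \eqref{eq:k},
$$\frac{d'k}{80q\mu}=Rq\,\frac{d'}d,\qquad\frac{dk'}{80q\mu}=Rq\,\frac d{d'}.$$
We claim that $R\ll L$, and may assume that $R\ge1$. By Step 2, the inequalities of Proposition \ref{prop:exchange} hold for $(u,x,v)=(w,v',v)$ with
$$a_1=\frac{d'}{160},\quad k_1=\min\Big\{\frac{k'}{160},q\Big\},\quad a_2=Rq\,\frac{d'}d,\quad k_2=\min\Big\{Rq\,\frac d{d'},q\Big\}.$$
As $d'\le N$, we have $k'\ge q^{5/2}/(LN)$ and $qd/d'\ge q^{19/9}/N$. So $k_1,k_2\ge200$ for large $q$, and the proposition applies.

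Step 1 gives $k_1\gg k'$, so $a_1k_1\gg\lambda^2/L$. Since $d\le d'$ and $R\ge1$, we also have $a_2k_2\ge Rq^2$. Now \eqref{eq:exchange} gives $\lambda^2\gg R\lambda^2/L$, which proves the claim.

The claim says that $\mu\gg\lambda^2/(L^2q^2)\ge q^{1/2}/L^2$. In particular $\mu\ge2$ for large $q$, and therefore
$$dd'=\frac{16q\lambda^2}{\mu-1}\le\frac{32q\lambda^2}\mu\ll L^2q^3.$$
This establishes \eqref{eq:goal}. \qed

\section{Return to the examples}\label{sec:proofs}

Cocompact lattices exist in $\SL_3(F)$ for every $F$, by \cite{BH,CS}. The free groups of Theorem \ref{thm:lower} are not lattices, since they do not have property $(T)$. For the lower bounds it therefore remains to exhibit sets of pairwise opposite flags.

\subsection{Proof of Corollary \ref{ex:1}}{\it The fields $\Q_p$.}
In characteristic zero, each vertex stabilizer in $\SL_3(F)$ has a torsion-free subgroup of finite index. There are three orbits of vertices, so every discrete subgroup satisfies Assumption 1. Assumption 2 says that it is not a lattice. Thus \eqref{eq:main} follows from Theorem \ref{thm:upper}.

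For the lower bound we use the trace-zero construction of Pohoata \cite{Po}, which builds on \cite{HPVZ}. We repeat it, choosing the number field so as to cover every large prime.

Fix $n=2^j$ and a totally real Galois extension of $\Q$ with group $(\Z/2\Z)^{j+1}$. The decomposition group of an unramified prime $p$ has order at most two. So $p$ splits completely in one of the finitely many subfields $E$ of degree $n$. Let $\mathfrak p$ be a prime of $E$ above $p$, so that $\mathcal O_E/\mathfrak p=\F_p$, and put $B=\frac13p^{1/(2n)}$.

Consider the pairs $(x,a)\in\mathcal O_E^2$ such that $\Tr a=0$, and $|\sigma(x)|\le B$, $|\sigma(a)|\le B^2$ for every real embedding $\sigma$. Their number is
$$r\gg_nB^{n+2(n-1)}\gg_np^{3/2-1/n}.$$
To $(x,a)$ attach the point $(x,x^2+a)$ of $\F_p^2$ and the line through it of slope $2x$. The point attached to $(x',a')$ lies on this line exactly when
$$(x'-x)^2+a'-a\in\mathfrak p.$$
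All conjugates of this element have absolute value at most $6B^2<p^{1/n}$. Its norm is then smaller than $p$ in absolute value, so it belongs to $\mathfrak p$ only if it is zero. In that case $\Tr\big((x'-x)^2\big)=0$. As $E$ is totally real, $x'=x$, and then $a'=a$.

The $r$ flags are thus pairwise opposite. For $n\ge4$ and large $p$, Theorem \ref{thm:lower} gives a Zariski dense free group with
$$\delta\ge\frac54-\frac1{2n}-O_n\Big(\frac1{\log p}\Big).$$
Since $n$ is an arbitrary power of two, the corollary follows. \qed

\subsection{Proof of Corollary \ref{ex:2}}{\it Square order.}
The Hermitian curve in $\PP^2(\F_q)$ has $q^{3/2}+1$ points, and the tangent at each of them contains no other. Theorem \ref{thm:lower} with $r=q^{3/2}+1$ gives $\delta=5/4$. \qed

\subsection{Proof of Corollary \ref{ex:3}}{\it Non-tempered subgroups.}
Take lines $\ell_1,\ell_2$ meeting at $x_0$, and points $x_i\in\ell_i\setminus\{x_0\}$. Attach to each point of $\ell_1\setminus\{x_0,x_1\}$ the line joining it to $x_2$. Attach to each point of $\ell_2\setminus\{x_0,x_2\}$ the line joining it to $x_1$. These $r=2q-2\ge q+2$ flags are pairwise opposite. Theorem \ref{thm:lower} gives a Zariski dense Borel Anosov subgroup with $\delta>1$, so $L^2(\Gamma\backslash G)$ is not tempered. \qed

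\subsection{Proof of Corollary \ref{ex:4}}{\it Small sets.}
For bounded $q$ the claim holds by enlarging $C$, so let $q$ be large. Write $Y=\Gamma\backslash X$ and regard $S$ as an invariant subset of $X$. Put $b_0=q\max\{1000,2/c_0\}$, and suppose that $S$ spans more than $10b_0|S|$ edges of $Y$. Pruning gives a $(b_0,b_0)$-pair inside $S$.

Applying Proposition \ref{prop:square} repeatedly gives $(b_n,b_n)$-pairs within distance $n$ of $S$, where $b_{n+1}=c_0\min\{b_n^2/q,q^2\}$. The quantity $c_0b_n/q\ge2$ is squared at each step until $b_n=c_0q^2$, and this happens for some $n\ll\log\log q$.

Let $S'$ be the union of the two sets of the last pair. Then $\inn{M1_{S'},1_{S'}}\gg|S'|$, so Lemma \ref{lem:garland} gives $|S'|\gg|X|$. On the other hand $|S'|\le(2N+1)^n|S|$. Hence $|S|>q^{-C\log\log q}|X|$ for a suitable absolute constant $C$. \qed

\end{document}
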